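# Succinct certificates for second-order cone, geometric and cubic programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** A feasible polynomial system may have only irrational or exponentially long solutions. We show that for three basic classes, in arbitrary dimension, an arithmetic circuit of polynomial size computes a solution to doubly exponential accuracy. No nondegeneracy assumption is needed. As a result, exact feasibility of second-order cone programs and of geometric programs lies in $\mathsf{NP}^{\mathrm{PosSLP}}\cap\mathsf{coNP}^{\mathrm{PosSLP}}$, and cubic programming over polyhedra lies in $\mathsf{NP}^{\mathrm{PosSLP}}$. Mixed-binary second-order cone feasibility is $\mathsf{NP}^{\mathrm{PosSLP}}$-complete. Second-order cone feasibility is in $\mathsf{NP}$ if and only if PosSLP is.

## 1. Introduction

Bienstock, Del Pia and Hildebrand [BDH] ask when a polynomial optimization problem has a short rational solution, feasible or nearly feasible, that certifies feasibility. They construct such certificates for bounded systems in fixed dimension. They also describe the obstacles. A single cubic inequality over a polytope, or a second-order cone program (SOCP), can force irrational solutions. Convex quadratic inequalities can force exponentially many bits.

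We answer their question in arbitrary dimension for these classes, by describing a rational point through a computation of it. Checking such a description is the problem PosSLP: decide whether an integer built from $1$ by a given sequence of operations $+,-,\times$ is positive. A PosSLP oracle has the power of exact unit-cost rational arithmetic [ABKM].

### Previous results

A system of linear inequalities and one quadratic inequality has short rational solutions [Va]. Polynomial algorithms exist in fixed dimension [Re] and for a fixed number of homogeneous quadratic equations [Ba].

For the problems treated here, the best upper bounds I know come from general real algebraic methods.

- All of them lie in $\exists\mathbb R\subseteq\mathsf{PSPACE}$ [Ca].
- In 2026, $\exists\mathbb R$ was placed in the counting hierarchy [OA, Me]. The preprint [Me] gives $\mathsf{BPP}^{\mathsf C_3\mathsf P}$ for $\exists\mathbb R$, and $\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for semidefinite programming and hence for SOCP.
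- Exact duality [Ra, Hu] gives infeasibility certificates made of real numbers, with no short description.

In the other direction, PosSLP reduces to semidefinite feasibility [TV] and to threshold problems for recursive Markov chains [EY]. The compendium [SCM] records the conjecture $\exists\mathbb R=\mathsf{NP}^{\mathrm{PosSLP}}$. We prove the conjectured upper bound for three classes.

### Results

A *program* is a sequence of operations $+,-,\times,\div$ applied to $0$, $1$, any input numbers, and earlier results, with no division by zero. For an instance of size $\ell$, a *short program* has no inputs and has length $\operatorname{poly}(\ell)$. The rational coefficients of an instance may be given in binary or by programs.

An *SOCP system* consists of linear equations and inequalities $|A_ix+b_i|\le c_i\cdot x+d_i$, where $|\cdot|$ is the Euclidean norm. Linear and convex quadratic inequalities can be written in this form.

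**Theorem 1.**

(a) Feasibility of SOCP systems is in $\mathsf{NP}^{\mathrm{PosSLP}}\cap\mathsf{coNP}^{\mathrm{PosSLP}}$.

(b) If the system is feasible, then for every $k$ a program of length $\operatorname{poly}(\ell,k)$ computes a rational point that satisfies the equations exactly and the inequalities within $2^{-2^k}$. If the inequalities can be satisfied strictly, a short program computes an exactly feasible point.

(c) Feasibility of SOCP systems in which some variables are restricted to $\{0,1\}$ is $\mathsf{NP}^{\mathrm{PosSLP}}$-complete under polynomial-time many-one reductions.

(d) SOCP feasibility is in $\mathsf{NP}$ if and only if PosSLP is. The conjecture $\exists\mathbb R=\mathsf{NP}^{\mathrm{PosSLP}}$ holds if and only if the problem in (c) is $\exists\mathbb R$-complete.

**Theorem 2.** Let $f$ be a polynomial of degree at most three, not necessarily convex, and let $P$ be a polyhedron.

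(a) If $P$ is nonempty and bounded, a program of length $\operatorname{poly}(\ell,k)$ computes $x\in P$ with $f(x)\le\min_Pf+2^{-2^k}$.

(b) For arbitrary $P$, deciding whether $f\le0$ somewhere on $P$ is in $\mathsf{NP}^{\mathrm{PosSLP}}$. So is deciding whether $f$ is unbounded below on $P$.

A *geometric program* is a system $\sum_{j\in J_i}c_jx^{a_j}\le1$, $i=1,\dots,m$, in positive variables. Here $c_j>0$, and the exponents $a_j\in\mathbb Z^n$ are written in binary.

**Theorem 3.** Feasibility of geometric programs is in $\mathsf{NP}^{\mathrm{PosSLP}}\cap\mathsf{coNP}^{\mathrm{PosSLP}}$. The same holds for comparing a termination probability of a recursive Markov chain with a rational number.

Theorem 1 also puts two geometric decision problems, in any dimension, in $\mathsf{NP}^{\mathrm{PosSLP}}$: Euclidean Steiner tree, and shortest path in a union of convex polyhedra. One guesses the tree or the sequence of polyhedra, and an SOCP remains. Combined with $\mathrm{PosSLP}\in\mathsf{BPP}^{\mathsf{PP}}$ [Me], our theorems put all these problems in $\mathsf{MA}^{\mathsf{PP}}\subseteq\mathsf C_2\mathsf P$.

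The algorithms are nondeterministic, and general semidefinite programs are not covered.

### The idea

We need length polynomial in $\log\log(1/\varepsilon)$. Such a dependence is classical for one ball constraint [Ye]. The $\log(1/\varepsilon)$ dependence of interior-point methods is exponential here. Guessing a starting point for Newton's method also fails: the solution may be singular, or its basin doubly exponentially small.

Instead we zoom in on the solution and show that only polynomially many scales are critical. Near a critical scale we guess one more bit per coordinate. Elsewhere, one linear solve gains a number of bits proportional to the logarithmic distance from the nearest critical scale. This is in the spirit of the layered steps of Vavasis and Ye [VY] and of deflation for singular equations [LVZ].

## 2. Tools

Programs may depend arbitrarily on the data. We can therefore hard-wire:

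- a power $2^j$, in $O(\log(2+|j|))$ operations;
- a $b$-bit rational number, in $O(b)$ operations;
- the pivots of Gaussian elimination, so that bases, orthogonal projections and least-squares solutions cost polynomially many operations.

By tracking numerators and denominators, a machine with a PosSLP oracle can check that a short program never divides by zero and can find the sign of each of its values.

A bound is *doubly exponential* if it has the form $2^{2^{\operatorname{poly}(\ell)}}$. We use the following standard consequence of quantifier elimination and the bounds on sample points ([Re]; [BPR, Chapters 13–14]).

**Fact.** Suppose a nonempty subset of $\mathbb R^n$ is defined by a formula of length $\operatorname{poly}(\ell)$ with a bounded number of quantifier blocks. Then it contains a point whose norm is at most an explicit doubly exponential bound.

Values of programs, and powers with binary exponents, can be defined using extra variables. Adding a variable for a reciprocal gives corresponding lower bounds for nonzero quantities.

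**Lemma 4.** Let $\Sigma$ be a set of $s$ real numbers, and let $0<c\le1$, $\Delta_0\ge1$, $T\ge2$. Suppose a sequence $u_0,u_1,\dots$ satisfies $\operatorname{dist}(u_i,\Sigma)\le T$ and $u_i-u_{i+1}\ge1$. Suppose also that
$$u_i-u_{i+1}\ge c\operatorname{dist}(u_i,\Sigma)\quad\text{whenever }\operatorname{dist}(u_i,\Sigma)\ge\Delta_0 .$$
Then the sequence has $O(s(\Delta_0+c^{-1}\log T))$ terms.

*Proof.* Consider the terms whose nearest point in $\Sigma$ is a given $\sigma$. Only $O(\Delta_0)$ of them are within $\Delta_0$ of $\sigma$. Among the others, those at distance in $[2^j,2^{j+1})$ lie in an interval of length $2^{j+2}$ and are at least $c2^j$ apart. Sum over $j$ and $\sigma$. ∎

## 3. Recovering a hidden shear

Let $E=\mathbb R^k\times\mathbb R^k\times\mathbb R^l\times\mathbb R^k$, of dimension $n$. Give its four groups of coordinates $(x_0,x_1,w,x_2)$ the *weights* $0,1,1,2$. For $a\in\mathbb R^k$ and $R\ge1$ define
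$$N(a)x=(0,\ a\circ x_0,\ 0,\ a\circ x_1),\qquad U(a)=I+N(a)+\tfrac12N(a)^2,$$
$$D_Rx=(x_0,\ x_1/R,\ w/R,\ x_2/R^2),$$
where $\circ$ is the entrywise product. The operators $N(a)$ commute with one another, and
$$\|N(a)\|\le|a|,\qquad U(a)U(b)=U(a+b),\qquad D_RU(a)=U(a/R)D_R .$$

**Lemma 5.** Let $V=U(t^*)V^*$, where $V^*\subseteq E$ is a subspace and $|t^*|\le2^T$ for an integer $T\ge2$. Suppose there are $y\in V^*$ and $z\in(V^*)^\perp$ with
$$|y|,|z|\le B,\qquad y_{0,i}\,z_{2,i}\ge1\quad(i=1,\dots,k).$$
Then a program of length $\operatorname{poly}(n,\log B,\log T)$ computes, from a basis of $V$, a vector $t$ with $|t-t^*|\le1$.

*Proof.* We may assume $k\ge1$. All constants in $O(\cdot)$ are absolute.

**Critical scales.** Fix a basis matrix of $V^*$. The weight of a maximal minor is the sum of the weights of its coordinates. Let $c_j$ be the largest absolute value of a maximal minor of weight $j$, and put
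$$\Sigma=\{0\}\cup\Big\{\frac{\log_2(c_j/c_{j'})}{j-j'}:\ j\ne j',\ c_jc_{j'}\ne0\Big\}.$$
This set has $O(n^2)$ elements.

We maintain a vector $t$ and an integer $u\ge0$ with $|t-t^*|\le2^u$. We start from $t=0$, $u=T$ and stop at $u=0$. Let $\Delta=\operatorname{dist}(u,\Sigma)\le u$. Let $\Delta_0$ be a sufficiently large constant multiple of $\log(2nB)$.

If $\Delta<\Delta_0$, hard-wire a vector within $1/2$ of $2^{-u}(t^*-t)$ and add $2^u$ times this vector to $t$. This lowers $u$ by one.

If $\Delta\ge\Delta_0$, we will lower $u$ by $\lceil\Delta/8\rceil$ using $\operatorname{poly}(n,\log T)$ operations. Lemma 4 then completes the proof. Put
$$\alpha=2^{-\lfloor\Delta/4\rfloor},\qquad R=2^u/\alpha,\qquad a=(t^*-t)/R,$$
so that $|a|\le\alpha$. The program computes the orthogonal projector $\Pi$ onto
$$W=D_RU(-t)V=U(a)D_RV^* .$$

**Step 1: $D_RV^*$ is nearly graded.** Call a subspace *graded* if it is the direct sum of its intersections with the three weight spaces.

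The map $D_R$ multiplies minors of weight $j$ by $R^{-j}$. Since $\operatorname{dist}(\log_2R,\Sigma)\ge3\Delta/4$, any two nonzero numbers $c_jR^{-j}$ differ by a factor of at least $2^{3\Delta/4}$.

Write $D_RV^*$ as the graph of a matrix over the coordinates of its largest minor. By Cramer's rule, an entry joining coordinates of different weights is, up to sign, a minor of another weight divided by the largest minor. Its absolute value is therefore at most $2^{-3\Delta/4}$. Deleting these entries changes the matrix by at most $n2^{-3\Delta/4}\le\alpha^2$ in norm, and the new graph is graded.

Thus the projector $\Pi_1$ onto $D_RV^*$ is within $\alpha^2$ of a projector $\Pi_0$ that is block diagonal with respect to the weights.

**Step 2: linearization.** The space $W$ is the graph over $D_RV^*$ of the map $(I-\Pi_1)N(a)\Pi_1+O(\alpha^2)$. The projector onto the graph of a small map $C$ is $\Pi_1+C+C^{\mathsf T}+O(\|C\|^2)$. Hence
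$$\Pi=\Pi_0+C_0+C_0^{\mathsf T}+O(\alpha^2),\qquad C_0=(I-\Pi_0)N(a)\Pi_0 .$$
Here $C_0$ raises weight, $C_0^{\mathsf T}$ lowers it, and $\Pi_0$ preserves it.

Let $\Pi^+$ consist of the three blocks of $\Pi$ that raise weight. Define the computable linear map
$$\Phi(b)=(I-\Pi)N(b)\Pi .$$
Since $\Pi-\Pi_0=O(\alpha)$, we obtain
$$\|\Pi^+-\Phi(a)\|=O(\alpha^2).\tag{1}$$

**Step 3: $\Phi$ is well conditioned at every scale.** The vectors
$$y'=U(a)D_Ry\in W,\qquad z'=U(-a)^{\mathsf T}R^{-2}D_R^{-1}z\in W^\perp$$
have norm at most $e^\alpha B$. Since $U(a)$ commutes with $N(b)$,
$$\langle z',N(b)^2y'\rangle=\sum_iy_{0,i}z_{2,i}b_i^2\ge|b|^2 .$$
Splitting $N(b)y'$ into its components in $W^\perp$ and $W$ gives
$$\langle z',N(b)^2y'\rangle=\langle z',N(b)\Phi(b)y'\rangle+\langle z',\Phi(b)N(b)y'\rangle\le3B^2|b|\,\|\Phi(b)\| .$$
Therefore
$$|b|\le3B^2\|\Phi(b)\|\qquad\text{for all }b.\tag{2}$$

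**Step 4: the update.** Compute the vector $\hat a$ minimizing the Frobenius norm $\|\Pi^+-\Phi(\hat a)\|_F$. Then $\Phi(\hat a)$ is the orthogonal projection of $\Pi^+$ onto the image of $\Phi$, so (1) gives $\|\Phi(\hat a-a)\|_F=O(\sqrt n\,\alpha^2)$. By (2),
$$|t+R\hat a-t^*|=R|\hat a-a|=O(B^2\sqrt n\,\alpha)\,2^u\le2^{u-\lceil\Delta/8\rceil},$$
where the last inequality uses $\Delta\ge\Delta_0$. Replace $t$ by $t+R\hat a$. ∎

## 4. Second-order cone programming

Let $\mathbb S_m$ be the space of block diagonal symmetric matrices with $m$ blocks of size $2\times2$, with the trace inner product. The next theorem allows arbitrary real data.

**Theorem 6.** Suppose a subspace $L\subseteq\mathbb S_m$ contains a matrix $X^\circ$ with $I\preceq X^\circ\preceq\kappa I$, where $\kappa\ge4$. Then a program of length $\operatorname{poly}(m,\log\log\kappa)$ computes a positive definite element of $L$ from a basis of $L$.

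*Proof.* Let $X$ minimize $\operatorname{tr}X-\log\det X$ over the positive definite elements of $L$. Stationarity gives
$$X^{-1}-I\in L^\perp .$$
Pairing this matrix with $X$ and with $X^\circ$ gives
$$\operatorname{tr}X=2m,\qquad\operatorname{tr}X^{-1}\le\langle X^\circ,X^{-1}\rangle=\operatorname{tr}X^\circ\le2m\kappa .$$
So the eigenvalues of $X$ lie in $[1/(2m\kappa),2m]$.

**Scaling.** In each block of $X$, order the two coordinates so that $d=X_{11}\ge X_{22}$. Put $\theta=X_{21}/d$ and $f=X_{22}-d\theta^2$. Then $|\theta|\le1$, and both $d$ and $f=1/(X^{-1})_{22}$ lie between the eigenvalues of the block.

Call the block *thin* if $f\le1/2$. A block that is not thin has smallest eigenvalue at least $df/(2d)>1/4$.

For a thin block, choose powers of two $p,q$ such that $\gamma_1=d/p^2$ and $\gamma_2=f/q^2$ lie in $[1,4)$. Define
$$G(t)=\begin{pmatrix}p&0\\0&q\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
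The block equals $G(t^*)\operatorname{diag}(\gamma_1,\gamma_2)G(t^*)^{\mathsf T}$, where $t^*=\theta p/q$ and $|t^*|\le4m\sqrt\kappa$.

Now let $t$ and $t^*$ be vectors indexed by the thin blocks. Let $G(t)$ be the corresponding block diagonal matrix, equal to $I$ on the other blocks. Put
$$L(t)=G(t)^{-1}L\,G(t)^{-\mathsf T}.$$
Each $p$ and $q$ costs $O(\log\log(m\kappa))$ operations, so a basis of $L(0)$ can be computed within the claimed length.

**Applying Lemma 5.** Identify $\mathbb S_m$ with $E$ as follows. A thin block $Y$ supplies the coordinates $(Y_{11},Y_{21},Y_{22}/2)$ to $(x_0,x_1,x_2)$. The entries of the other blocks form $w$. Congruence by the matrices $\left(\begin{smallmatrix}1&0\\t_i&1\end{smallmatrix}\right)$ then acts as $U(t)$, so $L(0)=U(t^*)L(t^*)$.

With $G=G(t^*)$, put
$$Y=G^{-1}XG^{-\mathsf T}\in L(t^*),\qquad Z=4G^{\mathsf T}(X^{-1}-I)G=4(Y^{-1}-G^{\mathsf T}G).$$
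The matrix $Z$ is orthogonal to $L(t^*)$. The eigenvalues of $Y$ lie in $[1/4,4m]$. Also $\|G^{\mathsf T}G\|\le2m$, because $GG^{\mathsf T}\preceq X$ on thin blocks.

Let $y\in E$ represent $Y$, and let $z\in E$ represent the functional $\langle Z,\cdot\rangle$. Both have norm $O(m^2)$. On a thin block,
$$y_0=\gamma_1\ge1,\qquad z_2=2Z_{22}=8(1/\gamma_2-q^2)=8(1-f)/\gamma_2\ge1 .$$
Lemma 5 therefore computes $t$ with $|t-t^*|\le1$.

**Rounding.** The matrix $X'=G(t)^{-1}XG(t)^{-\mathsf T}$ belongs to $L(t)$. It is obtained from $Y$ by shears of size at most one on the thin blocks, so its eigenvalues lie in $[1/4,11m]$.

Hard-wire a matrix within $1/8$ of $X'$ in Frobenius norm, using $O(\log(2m))$ bits per entry. Its orthogonal projection onto $L(t)$ is still within $1/8$ of $X'$, and so is positive definite. Congruence by $G(t)$ gives the required element of $L$. ∎

**Corollary 7.** Consider $v=\min\{c\cdot x:A(x)\succeq0\}$, where $A(x)=A_0+\sum_{j=1}^nx_jA_j\in\mathbb S_m$. Let $K\ge4$ bound the norms of $c$, of all $A_j$, and of all feasible points. Suppose $A(x^\circ)\succeq I/K$ for some $x^\circ$. Then a program of length $\operatorname{poly}(m,n,\log\log K)$ computes from the data a feasible $x$ with $c\cdot x\le v+1/K$.

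*Proof.* Let $L$ consist of the block diagonal matrices
$$\Big(\tau I_2,\ \ \big(\tau/K-c\cdot x-\langle A_0,Y\rangle\big)I_2,\ \ \tau A_0+\sum_jx_jA_j,\ \ Y\Big),$$
where $Y\in\mathbb S_m$ and $\langle A_j,Y\rangle=\tau c_j$ for $j\ge1$. From a positive definite element of $L$, linear algebra recovers a corresponding triple $(\tau,x,Y)$. By weak duality, $x/\tau$ is the required point.

It remains to bound $\kappa$. Put $\nu=1/(4mK)$. Let $x$ minimize $c\cdot x-\nu\log\det A(x)$, and take $\tau=1$ and $Y=\nu A(x)^{-1}$. Then $\langle A_j,Y\rangle=c_j$ and $c\cdot x+\langle A_0,Y\rangle=1/(2K)$. Moreover
$$K^{-1}\operatorname{tr}Y\le\langle A(x^\circ),Y\rangle=c\cdot(x^\circ-x)+1/(2K)\le3K^2 .$$
So $A(x)$ and $Y$ have norm $(mnK)^{O(1)}$. Since their product is $\nu I$, their inverses do too. Apply Theorem 6. ∎

### Proof of Theorem 1

The inequality $|y|\le s$ holds if and only if there are numbers $h_j$ with
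$$\begin{pmatrix}s&y_j\\y_j&h_j\end{pmatrix}\succeq0\ \text{ for all }j,\qquad\Big(s-\sum_jh_j\Big)I_2\succeq0 .\tag{3}$$
The same equivalence holds with all inequalities strict. Conversely, every $2\times2$ semidefinite constraint is a second-order cone constraint.

**(b)** Suppose the system is strictly feasible. Rewrite it using (3), homogenize with a variable $\tau$, and add the block $\tau I_2$. Let $L$ be the space of matrices arising from solutions of the homogenized equations. It contains a positive definite matrix, so by the Fact it satisfies Theorem 6 with doubly exponential $\kappa$. Compute a positive definite element, solve for the variables, and divide by $\tau$.

If the system is merely feasible, first add $2^{-2^k}$ to each $d_i$.

**(a)** Write the system as $A(x)\succeq0$ in $\mathbb S_m$, treating each equation as two inequalities. By the Fact, for a doubly exponential $M$ we may add the blocks $\operatorname{diag}(M-x_j,M+x_j)$ without changing feasibility. Then
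$$v=\min\{t:A(x)+tI\succeq0\text{ for some }x\}$$
is attained, and the system is feasible exactly when $v\le0$. The Fact gives a doubly exponentially small $\delta>0$ such that $v\le0$ or $v>\delta$. Put
$$L=\Big\{\Big(\tau I_2,\ \tau(A_0+\delta I)+\sum_jx_jA_j\Big):\tau\in\mathbb R,\ x\in\mathbb R^n\Big\}.$$

If $v\le0$, then $L$ contains a positive definite matrix.

If $v>\delta$, then $L$ contains no nonzero positive semidefinite matrix. Indeed, $\tau>0$ would give $v\le\delta$, and $\tau=0$ forces $x=0$ through the added blocks. By separation, $L^\perp$ contains a positive definite matrix.

The spaces $L$ and $L^\perp$ cannot both contain positive definite matrices. In either case, the Fact and Theorem 6 give a short program for such a matrix. The verifier checks membership and definiteness with its oracle.

**(c)** Membership follows from (a) after guessing the binary variables.

For hardness, we first recall the reduction of Tarasov and Vyalyi [TV], which needs only second-order cones. The identities
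$$xy=\tfrac14\big((x+y)^2-(x-y)^2\big),\qquad(p-q)^2=(2p^2+2q^2)-(p+q)^2$$
express a PosSLP instance as $P^+-P^-$. Here $P^+$ and $P^-$ are computed from $0$ and $1$ by polynomially many additions, squarings and multiplications by positive constants.

For such a monotone circuit, take one variable per gate, and require it to be at least the gate's operation applied to the variables of its inputs. The minimum of the output variable is the value of the circuit. This SOCP is strictly feasible, so its dual SOCP attains the same value. Hence $P^+-P^-\ge1$ exactly when some dual objective value for $P^+$ exceeds some primal objective value for $P^-$ by at least one. That condition is an SOCP system.

Now take a language in $\mathsf{NP}^{\mathrm{PosSLP}}$. Negative oracle answers can also be expressed as positive ones, since an integer $N$ satisfies $N\le0$ exactly when $1-N>0$. Let a bit string $b$ list the guesses and oracle answers of a computation. The input is accepted exactly when, for some $b$, a polynomial-time computable SOCP system $Q(b)$ is feasible.

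Pad the systems $Q(b)$ to a common shape with integer coefficients. Write each coefficient as a difference of two binary numbers of fixed length. Their bits are outputs of a Boolean circuit in $b$, which we encode by linear inequalities in binary variables.

It remains to express products $w=\beta x$ of a bit $\beta$ and an unbounded real variable $x$. With new variables $r,r'$, impose
$$\begin{pmatrix}\beta&w\\w&r\end{pmatrix}\succeq0,\qquad\begin{pmatrix}1-\beta&x-w\\x-w&r'\end{pmatrix}\succeq0 .$$
These constraints can be satisfied exactly when $w=\beta x$.

**(d)** PosSLP reduces both to SOCP feasibility and to its own complement. So if SOCP feasibility is in $\mathsf{NP}$, then PosSLP is too. Conversely, $\mathrm{PosSLP}\in\mathsf{NP}$ implies $\mathrm{PosSLP}\in\mathsf{NP}\cap\mathsf{coNP}$, and then $\mathsf{NP}^{\mathrm{PosSLP}}=\mathsf{NP}$. The last assertion follows from (c). ∎

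## 5. Cubic programming

The key observation is that a cubic is multiplicatively close to its quadratic part near an interior global minimizer, however degenerate that minimizer is.

### Proof of Theorem 2(a)

**Normalization.** Write $P=\{x:s_i(x)\ge0\}$ with $s_i$ affine. Let $J$ be the set of constraints active at some minimizer. By the Fact, there is a minimizer $x^*$ with active set $J$ whose other slacks, and their reciprocals, have doubly exponential bounds. For $i\notin J$, choose a power of two $\tau_i$ with $\tau_i\le s_i(x^*)<2\tau_i$.

We work on the affine space $\mathcal A=\{x:s_i(x)=0\text{ for }i\in J\}$. If $\mathcal A$ is a point, linear algebra computes it. Otherwise give $\mathcal A$ the Euclidean metric
$$|x-x'|^2=\sum_{i\notin J}\big(s_i(x)-s_i(x')\big)^2/\tau_i^2 .$$
It is nondegenerate because $P$ is bounded. The unit ball about $x^*$ lies in $P$.

Put $\eta=10^{-3}$. Hard-wire approximations to the numbers $s_i(x^*)/\tau_i\in[1,2)$ and fit a point of $\mathcal A$ to them by least squares. This gives $x_0=x^*+h_0$ with $|h_0|\le\eta$.

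Expand
$$f(x^*+h)=f(x^*)+q(h)+c(h),$$
where $q(h)=\frac12\langle Hh,h\rangle$ and $c$ is a cubic form. For $|h|=1$, minimality gives $q(h)\pm c(h)\ge0$. By homogeneity,
$$|c(h)|\le|h|\,q(h)\qquad\text{for all }h.\tag{4}$$
Also $H\succeq0$, and $\|H\|\le2\max_P(f-f(x^*))$ has a doubly exponential bound.

**Proximal problems.** For $\rho>0$ define
$$\|h\|_\rho^2=|h|^2+2q(h)/\rho^2,\qquad g_\rho(x)=f(x)/\rho^2+\tfrac12|x-x_0|^2 .$$
Up to an additive constant,
$$g_\rho(x^*+h)=\tfrac12\|h\|_\rho^2+c(h)/\rho^2-\langle h_0,h\rangle .$$
By (4), $|c(h)|/\rho^2\le\frac12\|h\|_\rho^3$. By Banach's theorem, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. So the third derivative of $g_\rho$ has norm at most $3$ in the metric $\|\cdot\|_\rho$.

In this metric, the Hessian is therefore at least $0.7I$ on the ball $\|h\|_\rho\le1/10$, and the gradient at $h=0$ has norm at most $\eta$. The minimizer $h_\rho$ on this ball satisfies $\|h_\rho\|_\rho\le2\eta$. Newton's method, started anywhere in $\|h\|_\rho\le1/20$, converges to $h_\rho$ with errors $e_{j+1}\le3e_j^2$. Each step costs polynomially many operations.

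**Long steps.** We claim that if $\Gamma\ge1$ and $H$ has no eigenvalue in $(\rho^2/\Gamma^2,\rho^2\Gamma^2)$, then
$$\|h_\rho\|_{\rho/\Gamma}\le5\eta .\tag{5}$$

Write $h_\rho=h'+h''$, where $h''$ is the component in the eigenspaces with eigenvalues at most $\rho^2/\Gamma^2$. The vector $h''$ lies in the same ball, so $g_\rho(x^*+h_\rho)\le g_\rho(x^*+h'')$. With (4), this gives
$$(1-2\eta)\,q(h_\rho)\le(1+2\eta)\,q(h'')+\rho^2\eta|h'| .$$
Put $s=\Gamma\sqrt{2q(h_\rho)}/\rho$. Then $|h'|\le s/\Gamma^2$ and $2q(h'')\le4\eta^2\rho^2/\Gamma^2$, so
$$(1-2\eta)s^2\le4(1+2\eta)\eta^2+2\eta s .$$
Hence $s\le4\eta$, and $\|h_\rho\|_{\rho/\Gamma}^2=|h_\rho|^2+s^2\le20\eta^2$. This proves (5).

**The program.** Let $\Sigma$ consist of $-2^k$ and the numbers $\frac12\log_2\lambda$, for the positive eigenvalues $\lambda$ of $H$. We maintain $\rho=2^u$ and a computed point $x^*+h$ with $\|h\|_\rho\le1/20$. We start with $x_0$ and an integer $u=2^{\operatorname{poly}(\ell)}$ for which $\rho^2\ge\|H\|$.

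Put $\Gamma=2^{\lfloor\operatorname{dist}(u,\Sigma)\rfloor}$. In $O(\log\log(4\Gamma))$ Newton steps, get within $1/(100\Gamma)$ of $h_\rho$ in the norm $\|\cdot\|_\rho$. By (5), the new point satisfies
$$\|h\|_{\rho/(2\Gamma)}\le10\eta+\tfrac1{50}<\tfrac1{20}.$$
So we may replace $\rho$ by $\rho/(2\Gamma)$.

By Lemma 4, after $\operatorname{poly}(\ell,k)$ rounds we have $u\le-2^k$. The point lies in $P$ because $|h|\le1$. Its value exceeds $f(x^*)$ by at most $2q(h)\le\rho^2\le2^{-2^k}$. ∎

### Proof of Theorem 2(b)

By the Fact, intersecting $P$ with a doubly exponential box does not change whether $f\le0$ has a solution. If the resulting polytope is nonempty, the minimum on it is either at most $0$ or greater than a known doubly exponentially small $\delta$. A point of that polytope with $f\le\delta$ is thus a certificate, and (a) supplies one.

The Fact also gives a doubly exponential $M$ such that a finite infimum of $f$ on $P$ exceeds $-M$. So $f$ is unbounded below exactly when $f+M\le0$ somewhere on $P$. ∎

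## 6. Geometric programming

We use a consequence of the arithmetic–geometric mean algorithms [Br]. For $|z|\le2^k$, programs of length $\operatorname{poly}(k)$ compute $e^z$ from $z$ with relative error $2^{-2^k}$, and $z$ from $e^z$ with absolute error $2^{-2^k}$. The logarithm takes $O(k)$ mean iterations. Square roots and the exponential are obtained by Newton's method from hard-wired starting values.

### Proof of Theorem 3

By the Fact, we may add the constraints $x_r/M\le1$ and $1/(Mx_r)\le1$ for a doubly exponential $M$. Let the sets $J_1,\dots,J_m$ partition the $N$ monomials. With $y=\log x$, put
$$g_j(y)=a_j\cdot y+\log c_j,\qquad F_i=\sum_{j\in J_i}e^{g_j},\qquad F=\max_iF_i,\qquad v=\min F .$$
The added constraints make $F$ coercive. The system is feasible exactly when $v\le1$. By the Fact, $v$ has a doubly exponential bound, and either $v\le1$ or $v>1+\delta$ for a doubly exponentially small $\delta$.

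**Claim.** For every doubly exponentially small $\varepsilon\in(0,1)$, a short program computes $y$ with $F(y)\le v+\varepsilon$.

*Proof of the claim.* Changing each $\log c_j$ by at most $\varepsilon'$ changes $F$ by a factor between $e^{-\varepsilon'}$ and $e^{\varepsilon'}$. We may therefore assume that short programs compute the coefficients of the $g_j$.

Put $\nu=\varepsilon/(m+1)$, and let $(y^*,t^*)$ minimize $t-\nu\sum_i\log(t-F_i(y))$. Define
$$\sigma_i=t^*-F_i(y^*),\qquad\lambda_i=\nu/\sigma_i,\qquad G=\sum_i\lambda_iF_i .$$
Stationarity gives $\sum_i\lambda_i=1$ and $\nabla G(y^*)=0$. Hence $t^*-m\nu=G(y^*)\le v$ and $\nu\le\sigma_i\le v+1$.

Put $z_j^*=g_j(y^*)$, and $w_j=\lambda_ie^{z_j^*}\le v+1$ for $j\in J_i$. Since $F(y^*)\le v+1$, we have $|z_j^*|\le2^{\operatorname{poly}(\ell)}$. Whenever all the numbers $\Delta_j=g_j(y)-z_j^*$ lie in $[-1,1]$,
$$G(y)-G(y^*)=\sum_jw_j(e^{\Delta_j}-1-\Delta_j)\ge\tfrac13\sum_jw_j\Delta_j^2 .\tag{6}$$

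Hard-wire powers of two $\hat\sigma_i\in[\sigma_i/2,\sigma_i]$. We maintain computed numbers $z_j$ and powers of two $r_j$ with
$$|z_j-z_j^*|\le r_j\le(22N)^{-4}.$$
The initial values need only polynomially many bits.

In each round, compute $E_j\approx e^{z_j}$ with relative error at most $r_j^3$, and put
$$Q_j(z_j+s)=E_j\big(1+s+s^2/2-3r_j^3\big).$$
Taylor's theorem gives
$$e^z-7e^{z_j^*}r_j^3\le Q_j(z)\le e^z\qquad\text{for }|z-z_j|\le2r_j .$$
So $(y^*,t^*)$ is feasible for the convex problem
$$\min t\quad\text{subject to}\quad\sum_{j\in J_i}Q_j(g_j(y))+\hat\sigma_i\le t,\qquad|g_j(y)-z_j|\le2r_j .\tag{7}$$
Corollary 7, whose hypotheses we check below, computes a feasible $(y,t)$ with $t\le t^*+\nu$. This point satisfies
$$F_i(y)\le t^*+\nu-\hat\sigma_i+\frac7{\lambda_i}\sum_{j\in J_i}w_jr_j^3 .\tag{8}$$

Let $\omega=\max_jw_jr_j^3$. If $\omega\le\nu/(14N)$, the last term of (8) is at most $\sigma_i/2$. Then $F(y)\le t^*+\nu\le v+\varepsilon$, and we stop.

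Otherwise, average (8) with the weights $\lambda_i$:
$$G(y)-G(y^*)\le(m+1)\nu+7N\omega\le35N^2\omega .$$
For an index $j$ attaining $\omega$, inequality (6) gives
$$|\Delta_j|\le11Nr_j^{3/2}\le\tfrac12r_j^{5/4}.$$
Replace $z_j$ by $g_j(y)$, and $r_j$ by the power of two in $[\frac12r_j^{5/4},r_j^{5/4})$.

An index is updated only while $r_j^3>\nu/(14N(v+1))$. So there are polynomially many rounds, and all $1/r_j$ stay below one doubly exponential bound.

To apply Corollary 7 to (7), put $s_j=g_j(y)-z_j$ and replace $s_j^2$ by a variable $h_j$ with $s_j^2\le h_j\le1$. Add the bound $t\le K_0$, for a doubly exponential $K_0\ge10(v+1)$. The feasible set is bounded, since the added monomials control each coordinate of $y$. The point $y=y^*$, $h_j=1/2$, $t=K_0/2$ is strictly feasible with margin at least $\min_jr_j$. Thus one doubly exponential $K$ serves in every round, and the program lengths of the rounds simply add. This proves the claim.

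Exponentiating approximately gives a short program for a positive rational vector $\hat x$ such that $\hat y=\log\hat x$ satisfies $F(\hat y)\le v+2\varepsilon$. The numbers $F_i(\hat y)$ and $\nabla F_i(\hat y)$ are rational expressions in $\hat x$, so short programs compute them exactly.

**Feasibility.** If $v\le1$, take $2\varepsilon\le\delta$. Then $F(\hat y)\le1+\delta$, which certifies $v\le1$.

**Infeasibility.** Suppose $v>1+\delta$. By convex duality, there is a probability vector $\mu$ such that $G_\mu=\sum_i\mu_iF_i$ has minimum $v$.

On the unit ball about $\hat y$, the Hessian of $G_\mu$ has a doubly exponential bound $K_1$ independent of $\varepsilon$. Since $G_\mu(\hat y)\le v+2\varepsilon$, a gradient step of length $\sqrt\varepsilon$ shows that
$$|\nabla G_\mu(\hat y)|\le(2+K_1)\sqrt\varepsilon .$$
Choose an integer $b\le2^{\operatorname{poly}(\ell)}$, also independent of $\varepsilon$, with $M\max(\hat x_r,1/\hat x_r)\le2^b$ for all $r$. For a suitable doubly exponentially small $\varepsilon$,
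$$G_\mu(\hat y)-b\,\|\nabla G_\mu(\hat y)\|_1>1 .\tag{9}$$
Maximizing the left side over probability vectors $\mu$ is a linear program. An optimal vertex is obtained by solving a linear system. So a short program computes some $\mu$ satisfying (9).

The verifier checks that $\hat x>0$, that $\mu$ is a probability vector, the bound involving $b$, and (9). These checks prove infeasibility. A feasible $y$ would have $\|y-\hat y\|_\infty\le b$, and convexity with (9) would give $G_\mu(y)>1$.

**Recursive Markov chains.** By [EY], the termination probabilities form the least nonnegative fixed point $q$ of a polynomial map $\Psi$ with nonnegative rational coefficients. The zero coordinates of $q$ can be removed in polynomial time.

By monotonicity, $q$ is also the least nonnegative solution of $\Psi(x)\le x$. For $p>0$, it follows that $q_r\le p$ exactly when the geometric program
$$\Psi_i(x)/x_i\le1\ \text{ for all }i,\qquad x_r/p\le1$$
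is feasible. By the Fact, $q_r<p$ is equivalent to $q_r\le p-\delta$ for a doubly exponentially small $\delta$. ∎

## 7. What remains open

1. **Determinism.** The proof of Theorem 6 guesses the orders of magnitude $p,q$. I do not know whether SOCP feasibility is in $\mathsf P^{\mathrm{PosSLP}}$.
2. **Larger blocks.** Inequality (2) uses the fact that each unknown shear joins a large primal direction to a large dual direction. A $3\times3$ block can have an intermediate eigenvalue, and then this argument fails.
3. **Cubics.** I do not prove that cubic programming is PosSLP-hard. Removing the oracle from Theorem 2 would, however, put the sum-of-square-roots problem in $\mathsf{NP}$, since $\min_{x\ge0}(x^3/a-3x)=-2\sqrt a$.
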